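\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\myclaim}[3]{\begin{quotation}\noindent\emph{Claim #1.} #2\\[2mm]
\emph{Proof of claim.} #3\hfill{\footnotesize$\Box$}\end{quotation}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\etsp}{\textsc{Euclidean TSP}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\sg}{sg}

\title{A Dimension-Free Exact Algorithm for Euclidean TSP}
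\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Berg, Bodlaender, Kisfaludi-Bak and Kolay solved \etsp\ in $\Reals^d$ in $2^{O(n^{1-1/d})}$ time for fixed~$d$. The constant in their exponent is at least exponential in~$d$, and their algorithm needs exponential space. We give a deterministic algorithm whose running time is $2^{O(n^{1-1/d})}$ with an \emph{absolute} constant, for all $d\geq 2$ at once. It is therefore subexponential whenever $d=o(\log n)$. Moreover, $d$ can be replaced by the intrinsic dimension of the point set, whatever the ambient dimension is. The same time bounds can be achieved in polynomial space: exactly on the real RAM, and up to a factor $1+2^{-n^{1-1/d}}$ on a Turing machine.
\end{abstract}

\section{Introduction}
The \textsc{Traveling Salesman Problem} (TSP) asks for a cycle of minimum weight through all vertices of a weighted complete graph. It has served as a benchmark for exact algorithms since Bellman~\cite{Bellman} and Held and Karp~\cite{HeldKarp} solved it in $O(2^nn^2)$ time and exponential space. Gurevich and Shelah~\cite{GS} showed that polynomial space suffices if one accepts $4^{n+o(n)}$ time.

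In \etsp\ the vertices are $n$ points in $\Reals^d$ and the weights are their distances. The problem is NP-hard already in the plane~\cite{Papa}. For fixed $d$ it has the approximation schemes of Arora~\cite{Arora} and, in the plane, Mitchell~\cite{Mitchell}; see~\cite{KNW} for a much faster scheme.

Geometry also helps when an optimal tour is required. Kann~\cite{Kann} and Hwang, Chang and Lee~\cite{HCL} obtained $n^{O(\sqrt n)}$ time in the plane, and Smith and Wormald~\cite{SW} obtained $n^{O(n^{1-1/d})}$ time for every fixed~$d$. Sidiropoulos and Sridhar~\cite{SS} replaced $d$ in this bound by the fractal dimension $\delta>1$ of the point set, provided the ambient dimension is constant. The best bound so far is that of De Berg, Bodlaender, Kisfaludi-Bak and Kolay~\cite{BBKK}, who removed the logarithm from the exponent and reached $2^{O(n^{1-1/d})}$ for fixed~$d$.

A reduction from 3-SAT~\cite{BBKMZ} matches this bound under the Exponential Time Hypothesis (ETH). Two recent preprints~\cite{OpenAI,Claude} announce that ETH is false. The reduction still shows that the power $1-1/d$ cannot be lowered unless 3-SAT formulas of size $m$ can be solved in time $2^{m^{1-\Omega(1)}}$. Our results use neither ETH nor its refutation.

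The theorem of~\cite{BBKK} has two limitations. First, its separators may leave a fraction $4^d/(4^d+1)$ of the points on one side, so the bound it proves is $2^{c_dn^{1-1/d}}$ with $c_d\geq 4^d$. This beats the Held--Karp bound only for $d=O(\sqrt{\log n})$, although $n^{1-1/d}=o(n)$ for all $d=o(\log n)$. Second, the algorithm stores tables of exponential size, which the older and slower recursions do not need.

\paragraph{Our contribution}
We address both limitations. Throughout the paper, all constants hidden in $O$-notation are absolute.

\begin{theorem}\label{thm:main}
For all $d\geq 2$, an optimal tour of $n$ points in $\Reals^d$ can be computed deterministically in $2^{O(n^{1-1/d})}+O(dn^2)$ time. On the real RAM this time bound can be achieved in polynomial space.
\end{theorem}

In fact only the intrinsic dimension matters. For $\kappa\geq1$ and $\delta>1$, call a point set \emph{$(\kappa,\delta)$-homogeneous} if, for all $0<r\leq R$, a ball of radius $R$ contains at most $(\kappa R/r)^\delta$ of its points at pairwise distance at least~$r$. This is the notion of fractal dimension from~\cite{SS}, with the constant made explicit. Subsets of $\Reals^d$ are $(3,d)$-homogeneous by a volume argument, and sets of doubling dimension $\delta$ are $(8,\delta)$-homogeneous.

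\begin{theorem}\label{thm:intrinsic}
Let $\kappa\geq 1$ and $\delta>1$ be given, and put $\gamma=1-1/\delta$. An optimal tour of a $(\kappa,\delta)$-homogeneous set of $n$ points in $\Reals^D$ can be computed deterministically in $2^{O(\kappa\gamma^{-3}n^{\gamma})}+O(Dn^2)$ time. On the real RAM this time bound can be achieved in polynomial space.
\end{theorem}

For $\delta\geq2$ the exponent is $O(\kappa n^{1-1/\delta})$. Compared with~\cite{SS}, this removes both the logarithm from the exponent and the restriction on~$D$.

The proof has three ingredients. The first is a separator theorem without any loss in the dimension. Growing a ball or a cube around a dense cluster, as in~\cite{HarPeled,BBKK}, cannot guarantee constant balance, since doubling the radius may multiply the number of points by~$2^d$. We use such a ball only to fix a scale. We then map space onto a bounded set by a Lipschitz map, and cut along a random direction. Cutting a bounded image by a random hyperplane goes back to Miller, Teng, Thurston and Vavasis~\cite{MTTV}; see also Spielman and Teng~\cite{ST}.

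The second ingredient is a cheaper description of how the tour crosses the separator. A point can have $2^{\Omega(d)}$ plausible neighbors, so we cannot afford to guess the crossing edges. We guess only their endpoints on one side. As in~\cite{BBKK}, we charge a point according to how far it is from the separator. Here we measure this by its rank in a linear order.

The third ingredient handles connectivity. We attach to each partial solution a vector that behaves bilinearly under unions. It is a localized form of an identity of Goulden and Jackson~\cite{GJ}. Keeping a minimum-weight basis of these vectors is the rank-based approach of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN}, which is also used in~\cite{BBKK}. Summing the vectors instead saves space, in the spirit of Lokshtanov and Nederlof~\cite{LN}. Polynomial-space algorithms of this kind are known for Hamiltonicity in graphs of small treedepth~\cite{NPSW} and for problems on geometric intersection graphs~\cite{FGIS}. Our setting differs in that no sparse graph containing the optimal tour is given, so the separators have to be guessed within the sum.

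\paragraph{The model of computation}
As in~\cite{BBKK}, we work on the real RAM with square roots, and we count space in registers. The exponential-space algorithm uses this model mildly: it evaluates simple geometric predicates, and it adds and compares distances. The polynomial-space algorithm relies on unit-cost multiplication. It encodes weights as exponents, following Yuval~\cite{Yuval}, and the resulting numbers would take exponentially many bits to write down. The next theorem states what we can do with short numbers only. Following~\cite{BBKK}, we call symmetric weights $w$ \emph{almost Euclidean} if $|pq|<|p'q'|$ implies $w(p,q)<w(p',q')$.

\begin{theorem}\label{thm:bits}
Let $P$ be a set of $n$ rational points in $\Reals^d$, where $2\leq d\leq n$, and let $\ell$ be the length of the input. A deterministic Turing machine can compute the following in $2^{O(n^{1-1/d})}\ell^{O(1)}$ time and $\ell^{O(1)}$ space:
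\begin{enumerate}
\item[(i)] an optimal tour for almost Euclidean weights that are nonnegative integers of $O(n^{1-1/d})$ bits;
\item[(ii)] a tour whose Euclidean length is at most $1+2^{-n^{1-1/d}}$ times the optimum.
\end{enumerate}
\end{theorem}

We do not obtain a running time of $2^{o(n^{1-1/d})}$ for fixed~$d$. We return to this question in Section~\ref{sec:concl}.

\section{A dimension-free separator theorem}\label{sec:sep}
In this section we construct a short list of ways to split an instance in two, such that an optimal tour is compatible with at least one of them.

\paragraph{Notation and terminology}
Logarithms are to base~2, and $\ball(x,R)$ is a closed Euclidean ball. In Sections~\ref{sec:sep} and~\ref{sec:alg} we fix $\kappa\geq1$, $\delta>1$, and a set $P$ of $n\geq3$ points in $\Reals^D$ with $D\leq n$. We put\footnote{We assume that the integers $k(m)$ are available to the algorithm. Upper estimates within a constant factor would serve equally well.}
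\[
\gamma=1-1/\delta,\qquad k(m)=\lceil\kappa\gamma^{-2}m^{\gamma}\rceil,\qquad K=\kappa\gamma^{-3}n^{\gamma}.
\]
Since $\ln n\leq(2/\gamma)n^{\gamma/2}$, we have $n^{O(\log n)}=2^{O(K)}$.

An \emph{arc} is an ordered pair $(p,q)$ of distinct points. It has \emph{tail} $p$, \emph{head} $q$ and length~$|pq|$. A \emph{tour} is the arc set of a directed cycle through all of~$P$. We need only the following property of optimal tours. It is a quantitative form of the packing properties in~\cite{Kann,SW,BBKK}, and we prove it in Section~\ref{sec:packing}.

\begin{definition}
A set of arcs is \emph{$(\kappa,\delta)$-packed}, or simply \emph{packed}, if for all $0<r\leq R$ and every ball of radius $R$, at most $(\kappa R/r)^\delta$ of its arcs have length at least $r$ and an endpoint in the ball.
\end{definition}

Subsets of packed sets are packed, and the property is invariant under translation and scaling.

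\paragraph{Separators in a linear order}
Let $Q\subseteq P$ have $m$ points, and let $k=k(m)$. A \emph{separator} in an ordering $q_1,\dots,q_m$ of $Q$ is a pair $(A,X)$, where $A=\{q_1,\dots,q_j\}$ is a prefix and $X\subseteq A$. An arc \emph{crosses} $A$ if exactly one of its endpoints lies in~$A$. The pair \emph{separates} a set $E$ of arcs if every arc of $E$ that crosses $A$ has an endpoint in~$X$. It is \emph{balanced} if $A$ and $Q\setminus A$ both have at least $m/128$ points. Its cost is
\[
\cost(A,X)=\sum_{q_i\in X}\Big\lceil\log\Big(2+\frac{j+1-i}{k}\Big)\Big\rceil .
\]
Note that $|X|\leq\cost(A,X)$. Let $c_0=3\cdot10^5$; we make no attempt to optimize constants.

\begin{theorem}\label{thm:order}
Given $Q\subseteq P$ with $m\geq3$ points, we can compute in polynomial time $O(D^2)$ orderings of $Q$ with the following property. For every packed set $E$ of at most $m$ arcs on $Q$, one of the orderings has a balanced separator of cost at most $c_0k$ that separates~$E$.
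\end{theorem}

\begin{proof}
Among the balls that are centered at a point of $Q$ and contain at least $m/2$ points of $Q$, take a smallest one. Its radius is positive because $m\geq3$. Translate and scale so that it is $\ball(0,1)$. Call an ordered pair $(p,q)$ of points of $Q$ \emph{far} if $|p|\leq1$ and $|pq|\geq1$. By minimality, an open unit ball around a point of $Q$ contains fewer than $m/2$ points of~$Q$. Hence there are at least $m^2/4$ far pairs.

Define
\[
\psi(p)=\min\big(1,\max(0,3-|p|)\big),\qquad \phi(p)=\psi(p)\cdot(p,1)\in\Reals^{D+1}.
\]
The map $\phi$ has three properties.
\begin{itemize}
\item[(F1)] It vanishes outside $\ball(0,3)$, and $|\phi(p)|\leq\sqrt{10}<4$ for all~$p$.
\item[(F2)] It is 5-Lipschitz. Indeed, we may assume $|p|\leq3$, and then
\[
\phi(p)-\phi(q)=(\psi(p)-\psi(q))\,(p,1)+\psi(q)\,(p-q,0)
\]
has norm at most $(\sqrt{10}+1)|pq|$.
\item[(F3)] Every far pair has $|\phi(p)-\phi(q)|\geq1/3$. Here $\phi(p)=(p,1)$. If $\psi(q)=1$, the distance is $|pq|\geq1$. If $\psi(q)\leq2/3$, the last coordinates differ by at least $1/3$. Otherwise $|q|>2$, and so $|\psi(q)q|>4/3\geq|p|+1/3$.
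\end{itemize}

Let $G\subseteq\{-1,1\}^{D+1}$ be a multiset of size $O(D^2)$ such that the coordinates of a random $g\in G$ are uniform and 4-wise independent. Such a multiset can be built in polynomial time~\cite{ABI}. For every vector $v$ we have
\begin{equation}\label{eq:moments}
\Ex\,\langle g,v\rangle^2=|v|^2,\qquad \Ex\,\langle g,v\rangle^4\leq3|v|^4 .
\end{equation}
For each $g\in G$ we output an ordering $q_1,\dots,q_m$ of $Q$ by increasing value of $h(p)=\langle g,\phi(p)\rangle$, with ties broken arbitrarily. These orderings do not depend on~$E$. We now fix $E$, choose $g\in G$ at random, and show that the ordering works with positive probability.

\myclaim{1}{With probability at least $1/64$ there is an interval $J$ of length at least $1/6$ such that, for every $t\in J$, at least $m/128$ points have $h<t$ and at least $m/128$ points have $h>t$.}{By \eqref{eq:moments} and the Paley--Zygmund inequality, $|\langle g,v\rangle|\geq|v|/2$ with probability at least $(3/4)^2/3=3/16$. Let $N$ be the number of ordered pairs with $|h(p)-h(q)|\geq1/6$. By (F3) we have $\Ex N\geq3m^2/64$. Since $N\leq m^2$, it follows that $N\geq m^2/32$ with probability at least $1/64$.

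Suppose this happens. Let $a=\lceil m/128\rceil$, and let $J$ be the open interval from $h(q_a)$ to $h(q_{m+1-a})$. If $J$ were shorter than $1/6$, every pair counted by $N$ would involve one of the first $a-1$ or last $a-1$ points. This would give $N\leq4(a-1)m<m^2/32$.}

For an arc $e=(p,q)$ let $\ell_e=|h(p)-h(q)|$. Put $b=12m/k$ and
\[
\Lambda=\sum_{e\in E}\ell_e\big(1+\log(2+b\ell_e)\big).
\]

\myclaim{2}{$\Ex\Lambda\leq195k$.}{For $e=(p,q)$ let $\theta_e=|\phi(p)-\phi(q)|$. Arcs with $\theta_e=0$ contribute nothing. For the others,
\[
\log(2+b\ell_e)\leq\log(2+b\theta_e)+\log(1+\ell_e/\theta_e)\leq\log(2+b\theta_e)+2\ell_e/\theta_e .
\]
By \eqref{eq:moments} we have $\Ex\ell_e^2=\theta_e^2$ and $\Ex\ell_e\leq\theta_e$. So $e$ contributes at most $\theta_e(3+\log(2+b\theta_e))$ in expectation.

Sort the nonzero values as $\theta_1\geq\theta_2\geq\cdots$. By (F1) and (F2), each of the first $i$ arcs has an endpoint in $\ball(0,3)$ and has length at least $\theta_i/5$, where $\theta_i/5<3$. As $E$ is packed, $i\leq(15\kappa/\theta_i)^\delta$, that is, $\theta_i\leq15\kappa i^{-1/\delta}$. Since $k\geq\kappa m^{1-1/\delta}$ and $i\leq m$, we get $b\theta_i\leq180(m/i)^{1/\delta}$, and hence $2+b\theta_i\leq 2^8m/i$. Therefore
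\begin{align*}
\Ex\Lambda&\leq15\kappa\sum_{i=1}^m i^{\gamma-1}\big(11+\log(m/i)\big)
\leq15\kappa\int_0^m x^{\gamma-1}\big(11+\log(m/x)\big)\,\mathrm{d}x\\
&=15\kappa m^\gamma\Big(\frac{11}{\gamma}+\frac{\log e}{\gamma^2}\Big)\leq195k,
\end{align*}
where the second inequality holds because the integrand is decreasing.}

By Markov's inequality, $\Lambda>128\cdot195k$ has probability at most $1/128$. So we can fix $g$ such that the interval $J$ exists and $\Lambda\leq128\cdot195k$. To convert differences of $h$ into differences of rank, we use a form of the Hardy--Littlewood maximal inequality.

\myclaim{3}{There is a set $U\subset\Reals$ of measure $1/12$ such that, for all $t\notin U$ and $y>0$, at most $12my$ points $q\in Q$ satisfy $t-y\leq h(q)<t$.}{Place closed intervals $U_1,\dots,U_m$ of length $1/(12m)$ as follows. The interval $U_1$ starts at $h(q_1)$. For $i>1$, the interval $U_i$ starts at $h(q_i)$ or at the right end of $U_{i-1}$, whichever is larger. Their interiors are disjoint, so their union $U$ has measure $1/12$. By induction, $U$ contains the whole segment from $h(q_i)$ to the right end of~$U_i$. Thus $t\notin U$ and $t-y\leq h(q_i)<t$ imply $U_i\subseteq[t-y,t]$. At most $12my$ of the intervals fit there.}

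For $t\in J\setminus U$ let $A_t=\{q\in Q\mid h(q)<t\}$, say $A_t=\{q_1,\dots,q_j\}$. Let $X_t$ consist of the endpoints in $A_t$ of the arcs of $E$ that cross~$A_t$. Then $(A_t,X_t)$ is balanced and separates~$E$.

Suppose $e$ crosses $A_t$ and has endpoint $q_i\in A_t$. Then $h$ maps each of $q_i,\dots,q_j$ into $[t-\ell_e,t)$, so $j+1-i\leq12m\ell_e$ by Claim~3. Hence $q_i$ adds at most $1+\log(2+b\ell_e)$ to the cost. Moreover, $e$ crosses $A_t$ only for $t$ in an interval of length~$\ell_e$. It follows that
\[
\int_{J\setminus U}\cost(A_t,X_t)\,\mathrm{d}t\leq\Lambda .
\]
The set $J\setminus U$ has measure at least $1/12$. So for some $t$ the cost is at most $12\cdot128\cdot195k\leq c_0k$.
\end{proof}

\begin{lemma}\label{lem:count}
For a given ordering and prefix $A$, there are $2^{O(k)}$ sets $X\subseteq A$ with $\cost(A,X)\leq c_0k$. They can be listed with polynomial delay in polynomial space.
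\end{lemma}

\begin{proof}
Their number is at most
\[
4^{c_0k}\sum_{X\subseteq A}4^{-\cost(A,X)}\leq4^{c_0k}\prod_{r\geq1}\Big(1+\frac{1}{(2+r/k)^{2}}\Big)\leq4^{c_0k}e^{k/2}.
\]
The family is closed under taking subsets, so backtracking lists it.
\end{proof}

\paragraph{Splitting a subproblem}
A \emph{subproblem} of \emph{size} $s\geq1$ is a pair $\sigma=(O,I)$ of $s$-element subsets of~$P$. We write $Q(\sigma)=O\cup I$, and we call the symmetric difference $\partial\sigma=O\triangle I$ its \emph{boundary}. A \emph{partial solution} of $\sigma$ is a set $\pi$ of $s$ arcs whose tails form $O$ and whose heads form~$I$. Its connected components are cycles and paths, and the paths lead from $O\setminus I$ to $I\setminus O$. The tours are the connected partial solutions of $(P,P)$.

A \emph{split} of $\sigma$ is a pair of subproblems $\sigma_1=(O_1,I_1)$ and $\sigma_2=(O_2,I_2)$ such that $O_1,O_2$ partition $O$ and $I_1,I_2$ partition~$I$. Its \emph{overlap} is $Y=Q(\sigma_1)\cap Q(\sigma_2)$. Each point of $Y$ needs its outgoing arc in one part and its incoming arc in the other. Hence
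\begin{equation}\label{eq:boundary}
Y\cap\partial\sigma=\emptyset\qquad\text{and}\qquad\partial\sigma_j=(\partial\sigma\cap Q(\sigma_j))\cup Y\quad\text{for } j=1,2.
\end{equation}
A partial solution $\pi$ \emph{respects} the split if $\pi=\pi_1\cup\pi_2$ for partial solutions $\pi_j$ of~$\sigma_j$. In that case $\pi_1$ and $\pi_2$ are unique.

\begin{theorem}\label{thm:split}
Let $\sigma$ be a subproblem of size $s\geq2$, and let $k=k(|Q(\sigma)|)$. There is a list $\cC(\sigma)$ of splits of $\sigma$ such that
\begin{enumerate}
\item[(i)] in each split both parts have size at most $\frac{511}{512}s$, and the overlap has $O(k)$ points;
\item[(ii)] the list has $n^{O(1)}2^{O(\min(k,n))}$ entries;
\item[(iii)] every packed partial solution of $\sigma$ respects at least one entry.
\end{enumerate}
The list can be generated in $n^{O(1)}2^{O(k)}$ time and polynomial space.
\end{theorem}

\begin{proof}
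Let $\sigma=(O,I)$, $Q=Q(\sigma)$ and $m=|Q|$, so that $s\leq m\leq2s$. If $m\leq256c_0k$, we list all splits whose first part has size $\lfloor s/2\rfloor$. There are at most $4^m$ of them, and (i)--(iii) are immediate.

Now let $m>256c_0k$. We run through the orderings of Theorem~\ref{thm:order}, through their separators $(A,X)$ of cost at most $c_0k$, and through all $X^+\subseteq X\cap O$ and $X^-\subseteq X\cap I$. For each choice we put
\[
O_1=(O\cap A)\setminus X^+,\qquad I_1=(I\cap A)\setminus X^-,\qquad O_2=O\setminus O_1,\qquad I_2=I\setminus I_1 .
\]
We keep the choice if it defines a split whose parts have size at most $\frac{511}{512}s$. The overlap is contained in $X$, so (i) holds. Lemma~\ref{lem:count} and $k\leq m\leq n$ give (ii), as well as the time and space bounds.

For (iii), let $\pi$ be packed, and let $(A,X)$ be the separator that Theorem~\ref{thm:order} provides for $E=\pi$. Let $\pi_1$ consist of the arcs of $\pi$ with both endpoints in $A$, and let $\pi_2=\pi\setminus\pi_1$. The corresponding split arises when $X^+$ and $X^-$ are the tails and the heads, respectively, that the crossing arcs have in~$A$. Every point of $A\setminus X$ is an endpoint of an arc of $\pi_1$, and every point of $Q\setminus A$ is an endpoint of an arc of~$\pi_2$. Since $|X|\leq c_0k<m/256$, both sets have at least $m/256$ points. So $\pi_1$ and $\pi_2$ each have at least $m/512\geq s/512$ arcs, and the split is kept.
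\end{proof}

\section{Two exact algorithms for TSP}\label{sec:alg}
Let $w$ assign a real weight to every arc, and let $w(\pi)$ be the total weight of an arc set~$\pi$. In this section $w$ need not be related to the geometry.

\begin{theorem}\label{thm:tech}
Suppose that $P$ has a packed tour. A tour whose weight is at most that of every packed tour can be computed deterministically
\begin{enumerate}
\item[(a)] in $2^{O(K)}$ time, using the weights only in additions and comparisons;
\item[(b)] in $2^{O(K)}$ time and polynomial space on the real RAM;
\item[(c)] in $2^{O(K)}(W\ell)^{O(1)}$ time and $\ell^{O(1)}$ space on a Turing machine, if the points are rational, the weights are nonnegative integers, $W\geq 1$ is the largest weight, and $\ell$ is the input length.
\end{enumerate}
\end{theorem}

Part~(a) uses one algorithm, and parts (b) and~(c) use a second one. Both start from $(P,P)$ and recurse on the parts of the splits in $\cC(\sigma)$. We first bound this recursion.

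A subproblem at depth $i$ has size at most $(511/512)^in$, so the depth is $O(\log n)$. Its parameter $k$ is at most
\[
k_i=2\kappa\gamma^{-2}\big(2(511/512)^in\big)^\gamma .
\]
Since $(511/512)^\gamma\leq1-\gamma/512$, we have $\sum_ik_i=O(K)$. This has two consequences.
\begin{itemize}
\item[(R1)] Every subproblem that we reach has $|\partial\sigma|=O(K)$. Indeed, by \eqref{eq:boundary} each boundary point belongs to the overlap of one of the splits above~$\sigma$.
\item[(R2)] If each call at depth $i$ makes $n^{O(1)}2^{O(k_i)}$ further calls, then the total number of calls is $n^{O(\log n)}2^{O(K)}=2^{O(K)}$.
\end{itemize}

\paragraph{Encoding connectivity}
Fix a linear order on $P$ and a point $p_0\in P$. Let $F$ be a set of arcs forming vertex-disjoint paths and cycles. Let $\iota_F$ be the order-preserving bijection from the last points of its paths to their first points, viewed as a set of arcs. Then $F\cup\iota_F$ is a permutation of the points covered by~$F$. We define
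\[
\sg(F)=(-1)^{\text{number of cycles of }F\cup\iota_F},\qquad \sg(\emptyset)=1 .
\]

\begin{lemma}\label{lem:sign}
Let $F_1$ and $F_2$ be disjoint arc sets whose union $F$ forms vertex-disjoint paths and cycles. Then $\sg(F)\sg(F_1)\sg(F_2)$ depends only on four sets: the first points and the last points of the paths of $F_1$, and those of~$F_2$.
\end{lemma}

\begin{proof}
Deleting a cycle from $F_j$ negates both $\sg(F_j)$ and $\sg(F)$. Shortcutting an inner point of a path of $F_j$ changes none of the signs, because the other set has no arc at that point. So we may assume that each $F_j$ is a bijection from its first points to its last points.

Any two such bijections are related by repeatedly exchanging the heads of two arcs. An exchange leaves $\iota_{F_j}$ and $\iota_F$ unchanged, and it multiplies both $F_j\cup\iota_{F_j}$ and $F\cup\iota_F$ by a transposition. It therefore negates both $\sg(F_j)$ and $\sg(F)$.
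\end{proof}

For a partial solution $\pi$ of $\sigma$ and a set $S\subseteq\partial\sigma$, define
\[
u_S(\pi)=\sum_F\sg(F).
\]
Here $F$ ranges over the unions of connected components of $\pi$ that do not cover $p_0$ and that cover exactly the points $S$ of~$\partial\sigma$. Let $u(\pi)$ be the vector of these $2^{|\partial\sigma|}$ integers.

If $\sigma=(P,P)$, then $\partial\sigma=\emptyset$ and $\pi$ consists of cycles. If $c$ of them avoid $p_0$, then $u_\emptyset(\pi)=\sum_i\binom ci(-1)^i$. Hence
\begin{equation}\label{eq:root}
u_\emptyset(\pi)=1\ \text{ if $\pi$ is a tour},\qquad u_\emptyset(\pi)=0\ \text{ otherwise}.
\end{equation}

\begin{lemma}\label{lem:bilinear}
Consider a split $(\sigma_1,\sigma_2)$ of $\sigma$ with overlap~$Y$. For $S\subseteq\partial\sigma$ and $T\subseteq Y$, write $S_j=(S\cap Q(\sigma_j))\cup T$. There are signs $\eps(S,T)$, each computable in polynomial time, such that all partial solutions $\pi_1$ of $\sigma_1$ and $\pi_2$ of $\sigma_2$ satisfy
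\[
u_S(\pi_1\cup\pi_2)=\sum_{T\subseteq Y}\eps(S,T)\,u_{S_1}(\pi_1)\,u_{S_2}(\pi_2).
\]
\end{lemma}

\begin{proof}
Let $F\subseteq\pi_1\cup\pi_2$ and $F_j=F\cap\pi_j$. Then $F$ is a union of components of $\pi_1\cup\pi_2$ if and only if each $F_j$ is a union of components of $\pi_j$ and the two cover the same subset $T$ of~$Y$. In this case, by \eqref{eq:boundary}, $F$ covers exactly $S$ in $\partial\sigma$ if and only if each $F_j$ covers exactly $S_j$ in~$\partial\sigma_j$. Also, $F$ avoids $p_0$ if and only if both $F_j$ do.

The paths of $F_j$ then have first points $S_j\cap O_j$ and last points $S_j\cap I_j$. By Lemma~\ref{lem:sign}, $\sg(F)=\eps(S,T)\sg(F_1)\sg(F_2)$ for a sign that does not depend on $\pi_1$, $\pi_2$ or~$F$. Summing over $F$ gives the identity.

To compute the sign, take for $F_j$ any bijection from $S_j\cap O_j$ to $S_j\cap I_j$. If these two sets differ in size, then $u_{S_j}(\pi_j)=0$ and the sign is irrelevant.
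\end{proof}

\subsection{An algorithm based on representative sets}
Algorithm~\ref{alg:rep} works with the vectors $u(\pi)$ modulo~2. It computes them directly for single arcs, and by Lemma~\ref{lem:bilinear} for unions.

\begin{algorithm}[ht]
\caption{\emph{Represent}$(\sigma)$}\label{alg:rep}
\begin{algorithmic}[1]
\If{$\sigma$ has size 1} \Return the set of its (at most one) partial solutions \EndIf
\State $\cR\gets\emptyset$
\ForAll{$(\sigma_1,\sigma_2)\in\cC(\sigma)$}
  \State $\cR_1\gets$ \emph{Represent}$(\sigma_1)$; \ $\cR_2\gets$ \emph{Represent}$(\sigma_2)$
  \State add $\pi_1\cup\pi_2$ to $\cR$ for all $\pi_1\in\cR_1$ and $\pi_2\in\cR_2$
\EndFor
\State scan $\cR$ by increasing weight, discarding $\pi$ if $u(\pi)$ is in the $\mathbb{F}_2$-span of the earlier vectors\label{line:reduce}
\State \Return $\cR$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(a)]
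We show by induction on the size of $\sigma$ that the returned set $\cR$ has the following property. For every packed partial solution $\pi$ of $\sigma$, the vector $u(\pi)$ lies in the $\mathbb{F}_2$-span of
\[
\{u(\pi')\mid\pi'\in\cR,\ w(\pi')\leq w(\pi)\}.
\]
This is trivial for size~1. Otherwise $\pi$ respects a split in $\cC(\sigma)$, and its parts $\pi_1$ and $\pi_2$ are packed. By induction, $u(\pi_j)$ is a sum of vectors $u(\pi'_j)$ with $\pi'_j\in\cR_j$ and $w(\pi'_j)\leq w(\pi_j)$. By Lemma~\ref{lem:bilinear}, $u(\pi)$ is then a sum of vectors $u(\pi'_1\cup\pi'_2)$ with $w(\pi'_1\cup\pi'_2)\leq w(\pi)$. So the property holds before Line~\ref{line:reduce}, and that line preserves it.

Now let $\sigma=(P,P)$, and let $\pi$ be a lightest packed tour. By \eqref{eq:root} and the property, $\cR$ contains a tour of weight at most $w(\pi)$.

Each returned set has at most $2^{|\partial\sigma|}$ members. By (R1), a call therefore takes $2^{O(K)}$ time apart from its recursive calls. By (R2) there are $2^{O(K)}$ calls.
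\end{proof}

\subsection{An algorithm that uses polynomial space}
A partial solution may respect many splits, and we allow it to be counted many times. Define its \emph{multiplicity} by $\mu_\sigma(\pi)=1$ if $\sigma$ has size~1, and otherwise by
\[
\mu_\sigma(\pi)=\sum\mu_{\sigma_1}(\pi_1)\,\mu_{\sigma_2}(\pi_2),
\]
where the sum is over the entries $(\sigma_1,\sigma_2)$ of $\cC(\sigma)$ that $\pi$ respects. Multiplicities are nonnegative integers and do not depend on the weights. By Theorem~\ref{thm:split}(iii) and induction, they are positive for packed partial solutions.

Let $L=2^{O(n)}$ be an integer bounding the length of all lists. By induction, the multiplicities for a subproblem of size $s$ add up to at most $L^{s-1}$. Put $\Gamma=L^n$.

Assume for now that the weights are nonnegative integers. For $S\subseteq\partial\sigma$ define the polynomial
\[
Z_{\sigma,S}(x)=\sum_\pi\mu_\sigma(\pi)\,u_S(\pi)\,x^{w(\pi)},
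\]
where $\pi$ ranges over all partial solutions of~$\sigma$. For size at least~2, Lemma~\ref{lem:bilinear} gives
\begin{equation}\label{eq:rec}
Z_{\sigma,S}(x)=\sum_{(\sigma_1,\sigma_2)\in\cC(\sigma)}\ \sum_{T\subseteq Y}\eps(S,T)\,Z_{\sigma_1,S_1}(x)\,Z_{\sigma_2,S_2}(x),
\end{equation}
where $Y$, $\eps$, $S_1$ and $S_2$ refer to the current split. For size~1 the polynomial is $0$ or $\pm x^{w(e)}$ for a single arc~$e$.

The inner sum in \eqref{eq:rec} runs over subsets of the \emph{new} overlap only, while the state $S$ of the old boundary is passed down. So a call at depth $i$ makes $n^{O(1)}2^{O(k_i)}$ further calls. Let $Z=Z_{(P,P),\emptyset}$. By (R2), given the values $x^{w(e)}$ in any commutative ring, we can evaluate $Z(x)$ by depth-first recursion with $2^{O(K)}$ operations. At any moment we store only polynomially many ring elements and other data.

By \eqref{eq:root},
\[
Z(x)=\sum_{\pi\text{ a tour}}\mu_{(P,P)}(\pi)\,x^{w(\pi)} .
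\]
Its coefficients are thus nonnegative, with sum at most~$\Gamma$. Let $w^*$ be the smallest exponent that occurs in~$Z$. It is the weight of a tour, and it is at most the weight of every packed tour.

It suffices to be able to compute $w^*$ when some arcs are \emph{forbidden}, which means that their monomials $x^{w(e)}$ are replaced by~0. Indeed, we can go through the arcs one by one, and forbid an arc permanently whenever this leaves $w^*$ unchanged. Some tour $\pi$ of weight $w^*$ and positive multiplicity survives. Every arc outside $\pi$ is forbidden at its turn, so the remaining arcs are exactly those of~$\pi$.

\begin{proof}[Proof of Theorem~\ref{thm:tech}(c)]
The degree of $Z$ is at most $nW$. For a prime $p>nW+1$ and $0\leq t\leq nW$, the coefficient of $x^t$ is congruent modulo $p$ to
\[
-\sum_{a=1}^{p-1}Z(a)\,a^{-t}.
\]
We evaluate this for the first $\lceil\log\Gamma\rceil+1$ such primes, all of which are $(nW)^{O(1)}$. Their product exceeds $\Gamma$, so a coefficient is zero if and only if all its residues are. Trying every $t$ yields~$w^*$.

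It remains to compute the orderings of Theorem~\ref{thm:order}. Comparing two values of $h$ involves at most three square roots of rational numbers, so it can be done exactly in polynomial time.
\end{proof}

For real weights we first apply the weight reduction of Frank and Tardos~\cite{FT}. We repeat their argument to show that it works for real inputs.

\begin{lemma}\label{lem:FT}
Given $w\in\Reals^N$, a real RAM can compute in time polynomial in $N$ and $n$ an integer vector $\bar w$ with the following properties. Its entries have polynomially many bits, and $\langle w,z\rangle$ and $\langle\bar w,z\rangle$ have the same sign for all integer vectors $z$ with $\|z\|_1\leq2n$.
\end{lemma}

\begin{proof}
If $w=0$, return $0$. Otherwise scale $w$ so that $\|w\|_\infty=1$, and let $M=2^{N^2}(8n)^N$. By bisection, find a rational vector $\alpha$ with $\|\alpha-w\|_\infty\leq1/(8nM)$. The simultaneous approximation algorithm of Lenstra, Lenstra and Lov\'asz~\cite{LLL} finds in polynomial time an integer $1\leq q\leq M$ and an integer vector $v$ with $\|q\alpha-v\|_\infty\leq1/(8n)$.

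Then $w'=qw-v$ satisfies $\|w'\|_\infty\leq1/(4n)$. In particular, $w'$ vanishes wherever $w$ is $0$ or $\pm1$, so its support is smaller than that of~$w$. Since $|\langle w',z\rangle|\leq1/2$, the sign of $\langle w,z\rangle$ is that of the integer $\langle v,z\rangle$ if the latter is nonzero, and that of $\langle w',z\rangle$ otherwise. We compute $\bar w'$ recursively and return $(2n\|\bar w'\|_\infty+1)v+\bar w'$. There are at most $N$ rounds, and each adds $O(\log M)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(b)]
Apply Lemma~\ref{lem:FT} to the vector of arc weights, and then add a common integer to all weights to make them nonnegative. Neither step changes how two tours compare.

Let $x=1/(2\Gamma)$, and compute the values $x^{w(e)}$ by repeated squaring. Let $t$ be an integer. If $w^*\leq t$, then $Z(x)\geq x^t$. If $w^*>t$, or if $Z$ is the zero polynomial, then $Z(x)\leq\Gamma x^{t+1}<x^t$. So one evaluation of $Z$, followed by a binary search on $t$, determines~$w^*$.
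\end{proof}

\section{Optimal tours are packed}\label{sec:packing}
We now show that Theorem~\ref{thm:tech} applies to optimal tours. As in~\cite{Kann,SW,BBKK}, we exchange two edges. Suppose a tour contains arcs $(p,q)$ and $(p',q')$ on four distinct points. Replacing the edges $pq$ and $p'q'$ by $pp'$ and $qq'$, and reversing one of the two remaining paths, gives another tour.

The first part of the next theorem sharpens the constants in the packing property of~\cite{BBKK}. The second part uses the actual distances to eliminate the ambient dimension.

\begin{theorem}\label{thm:packing}
Let $\pi$ be a tour of a point set~$P$.
\begin{enumerate}
\item[(i)] If $P\subset\Reals^d$ and $\pi$ is optimal for almost Euclidean weights, then $\pi$ is $(150,d)$-packed.
\item[(ii)] If $P\subset\Reals^D$ is $(\kappa,\delta)$-homogeneous and $\pi$ has minimum Euclidean length, then $\pi$ is $(68\kappa,\delta)$-packed.
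\end{enumerate}
\end{theorem}

\begin{proof}
Fix a ball of radius $\rho$. Let $(p,q)$ and $(p',q')$ be two arcs of $\pi$ with tails in this ball and with lengths $a\geq a'>2\rho$. Since $|pp'|\leq2\rho$, the four endpoints are distinct. Put $v=q-p$ and $v'=q'-p'$, so that
\begin{equation}\label{eq:heads}
|qq'|\leq|v-v'|+2\rho .
\end{equation}

(i) Suppose that $a'\geq5\rho$ and $|v/a-v'/a'|\leq1/2$. Then
\[
|v-v'|\leq|v-(a'/a)v|+|(a'/a)v-v'|\leq(a-a')+a'/2 .
\]
By \eqref{eq:heads} this gives $|qq'|<a$. We also have $|pp'|<a'$. So the exchange lowers the weight of the tour, a contradiction.

Hence the arcs of length at least $5\rho$ with tail in the ball have unit direction vectors that are pairwise more than $1/2$ apart. By a volume argument there are at most $5^d$ such arcs. Reversing the tour gives the same bound for heads.

Now let $0<r\leq R$ and $\rho=r/5$. The points of $P$ in a ball of radius $R$ are covered by the balls of radius $\rho$ around a maximal $\rho$-separated subset of them. This subset has at most $(3R/\rho)^d$ points. So the number of arcs of length at least $r$ with an endpoint in the large ball is at most $2\cdot5^d(15R/r)^d\leq(150R/r)^d$.

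(ii) Suppose that three arcs of length at least $17\rho$ have their tails in the ball. The sum of their unit direction vectors has nonnegative squared norm, so two of these vectors have inner product at least $-1/2$. For these two arcs,
\[
|v-v'|^2\leq a^2+aa'+a'^2\leq\big(a+\tfrac34a'\big)^2,
\]
where the second inequality uses $a\geq a'$. By optimality and \eqref{eq:heads},
\[
a+a'\leq|pp'|+|qq'|\leq a+\tfrac34a'+4\rho .
\]
Thus $a'\leq16\rho$, a contradiction.

The same holds for heads, so at most four arcs of length at least $17\rho$ have an endpoint in the ball. The covering argument with $\rho=r/17$ now gives the bound $4(17\kappa R/r)^\delta\leq(68\kappa R/r)^\delta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:intrinsic}]
If the ambient dimension $D$ exceeds $n$, we first move the points isometrically into $\Reals^n$ by Gram--Schmidt orthogonalization, in $O(Dn^2)$ time. Theorem~\ref{thm:intrinsic} then follows from Theorem~\ref{thm:packing}(ii) and Theorem~\ref{thm:tech}(a),(b). Theorem~\ref{thm:main} is the case $\kappa=3$ and $\delta=d$, where $\gamma\geq1/2$.
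\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bits}]
Part~(i) follows from Theorem~\ref{thm:packing}(i) and Theorem~\ref{thm:tech}(c).

For~(ii), let $\Delta$ be the diameter of $P$, and let $\eta=2^{-\lceil n^{1-1/d}\rceil}$. Choose a rational number $\lambda$ between $\eta\Delta/(2n)$ and $\eta\Delta/n$, and put $w(p,q)=\lceil|pq|/\lambda\rceil$. Then $W=2^{O(n^{1-1/d})}$. A shortest Euclidean tour $\pi^*$ is $(150,d)$-packed, so Theorem~\ref{thm:tech}(c) returns a tour $\pi$ with $w(\pi)\leq w(\pi^*)$. The length of $\pi$ exceeds that of $\pi^*$ by at most $n\lambda\leq\eta\Delta$, and $\pi^*$ has length at least~$\Delta$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:intrinsic} does not extend to abstract doubling metrics unless it extends to the general problem. Given symmetric weights $w_{ij}\in[0,1]$ on $\{1,\dots,n\}$, let the distance between $i\neq j$ be $2^i+2^j+w_{ij}$. This is a metric, and it is within a factor~4 of the metric of the points $2^1,\dots,2^n$ on the line. Yet the length of every tour is its $w$-weight plus a fixed constant.
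\end{remark}

\section{Concluding remarks}\label{sec:concl}
We have shown that the bound $2^{O(n^{1-1/d})}$ for \etsp\ holds with one constant in all dimensions, that it depends only on the intrinsic dimension, and that it does not require exponential space. Two stronger statements remain open.

The first is a running time of $2^{o(n^{1-1/d})}$. If the saving were to hold uniformly as $d$ grows, it would give a $2^{o(n)}$ algorithm for symmetric TSP with arbitrary weights: for small $\eps>0$, the distances $1+\eps w_{ij}$ are realized by a perturbed regular simplex in $\Reals^{n-1}$. For fixed $d$, it is tempting to apply the new satisfiability algorithms~\cite{OpenAI,Claude}. The obvious attempt cuts the instance into $q^d$ blocks, but this increases the total boundary by a factor of order~$q$. We did not find a way to recover that loss.

The second is an exact polynomial-space algorithm with running time $2^{O(n^{1-1/d})}$ that only adds and compares distances. Kluk and Nederlof~\cite{KN} proved that tropical circuits for TSP need $2^{\Omega(k\log\log k)}$ gates on some graphs of pathwidth~$k$. This suggests that, at least for $d\geq3$, a plain recursion with minima and sums will not be enough.

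\end{document}
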